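# Uniform regularity of the defect set of $p$-harmonic maps as $p$ goes to $2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the topological defects of $p$-harmonic maps defined on a domain of $\mathbb R^m$, $m\ge3$, when $p<2$ is close to $2$. For stationary maps into the circle, we prove an Allard-type theorem whose constants do not depend on $p$: where the rescaled energy density is close to one, the defect set is a $C^{1,\alpha}$ graph of codimension two. For minimizing maps into a compact manifold with finite fundamental group, we prove that the defect set is then a topological disk, whose flatness decays at the same rate up to an error of order $2-p$. If the target is the circle or has a fundamental group of order two, we deduce that, for $p$ close to $2$, the defect set of every minimizer is an embedded submanifold outside a closed set of dimension at most $m-4$. In dimension three, defect lines therefore neither branch nor cross, and the straight vortex is the only nonconstant entire minimizer with values in the circle.

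## 1. Introduction

Let $\Omega\subset\mathbb R^m$ be open, with $m\ge3$. Let $\mathcal N$ be a compact connected smooth Riemannian manifold without boundary which is not simply connected, and let $\widetilde{\mathcal N}$ be its universal covering. A boundary datum with values in $\mathcal N$ may have no extension of finite Dirichlet energy. One then works with the $p$-energy
$$\int_\Omega|Du|^p\,dx,\qquad 1<p<2,$$
which allows singularities of codimension two around which $u$ describes a noncontractible loop. These singularities model vortex filaments when $\mathcal N=\mathbb S^1$, and disclinations in liquid crystals when $\mathcal N=\mathbb{RP}^2$. They form the *defect set*
$$\Sigma=\Sigma(u)=\{x\in\Omega:\ u\text{ has no lifting in }W^{1,p}(B,\widetilde{\mathcal N})\text{ on any ball }B\text{ centered at }x\}.$$

As $p\nearrow2$, the energy multiplied by $2-p$ behaves like the area of $\Sigma$. The planar case was treated in [HL3, VV]. For stationary maps into the circle, Stern [St] proved that the defect sets converge in Hausdorff distance to the support of a stationary varifold. For minimizers in dimension three with $\pi_1(\mathcal N)$ finite, Bulanyi, Van Schaftingen and Van Vaerenbergh [BVV] proved that the energy concentrates on a network of segments $S_*$ solving a homotopical Plateau problem. For Abelian fundamental groups, a $\Gamma$-convergence theorem in terms of flat chains was obtained in [CLOO]. For Ginzburg–Landau functionals in every dimension, see [CFW].

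These results describe the limit, and say little about $\Sigma(u)$ itself. They are compatible with defect sets that carry loops, handles or crossings at scales vanishing with $2-p$. The introduction of [BVV] raises this issue: it discusses the fate of disclination loops, and leaves open whether the singular sets converge to $S_*$. For a fixed energy, singular sets of minimizers are rectifiable [NV, Ve], and in some models they are finite unions of Hölder curves that may cross [HL2, AHL]. These theorems do not apply uniformly here, since the energy diverges as $p\nearrow2$.

We prove regularity theorems for $\Sigma(u)$ that are uniform in $p$. Let $\ell$ be the length of a shortest noncontractible loop $\gamma:\mathbb S^1\to\mathcal N$, parametrized with constant speed. We set
$$\mu_u=\frac{2-p}{\kappa_p}|Du|^p\,dx,\qquad \Theta(x,r)=\frac{\mu_u(B_r(x))}{\omega_p\,r^{m-p}},$$
where
$$\kappa_p=2\pi\Bigl(\frac{\ell}{2\pi}\Bigr)^p,\qquad \omega_p=\int_{B_1^{m-2}}(1-|y|^2)^{\frac{2-p}2}\,dy .$$
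With this normalization, the *straight defect* $(y,z)\in\mathbb R^{m-2}\times\mathbb R^2\mapsto\gamma(z/|z|)$ has $\Theta(0,r)=1$. The flatness of $\Sigma$ at a point $x\in\Sigma$ is measured by
$$\beta(x,r)=\min_P\ \frac1r\max\Bigl\{\sup_{\Sigma\cap B_r(x)}\operatorname{dist}(\cdot,P),\ \sup_{P\cap B_r(x)}\operatorname{dist}(\cdot,\Sigma)\Bigr\},$$
where $P$ ranges over the affine $(m-2)$-planes through $x$.

We begin with the circle, for which no minimality is needed.

**Theorem 1.1.** *Given $\alpha,\eta\in(0,1)$, there exist $\delta,r_0>0$, depending only on $m,\alpha,\eta$, with the following property. Let $p\in[2-\delta,2)$, and let $u\in W^{1,p}(B_1,\mathbb S^1)$ be a stationary $p$-harmonic map with $0\in\Sigma$ and $\Theta(0,1)\le1+\delta$. Then, after a rotation, $\Sigma$ coincides in $B_{r_0}$ with the graph of a function $f:B^{m-2}_{r_0}\to\mathbb R^2$ such that*
$$r_0^{-1}\|f\|_\infty+\|Df\|_\infty+r_0^\alpha[Df]_{C^{0,\alpha}}\le\eta .$$

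The next theorem covers the targets of [BVV], in every dimension.

**Theorem 1.2.** *Let $\pi_1(\mathcal N)$ be finite. Given $\alpha,\eta\in(0,1)$, there exist $\delta,r_0,C>0$, depending only on $m,\mathcal N,\alpha,\eta$, with the following property. Let $p\in[2-\delta,2)$, and let $u\in W^{1,p}(B_1,\mathcal N)$ be a minimizing $p$-harmonic map with $0\in\Sigma$ and $\Theta(0,1)\le1+\delta$. Then:*

1. *$\beta(x,r)\le\eta\,(r/r_0)^\alpha+C(2-p)$ for all $x\in\Sigma\cap B_{r_0}$ and $r\le r_0$.*
2. *If $m=3$, then $\beta(x,r)\le C(2-p)$ for the same $x$ and $r$.*
3. *There is a bi-Hölder embedding of an $(m-2)$-disk into $\Sigma$, with exponents $1\pm\eta$, whose image contains $\Sigma\cap B_{r_0}$.*

For the two model targets, we can remove the density assumption outside a small set. The resulting bound has the same codimension as Almgren's bound for area-minimizing currents [Alm]. No bound on the energy is assumed.

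**Theorem 1.3.** *Let $\mathcal N=\mathbb S^1$ or $\pi_1(\mathcal N)\simeq\mathbb Z/2\mathbb Z$, and let $\alpha\in(0,1)$. There exists $p_0=p_0(m,\mathcal N,\alpha)<2$ such that, for every minimizing $p$-harmonic map $u:\Omega\to\mathcal N$ with $p\in[p_0,2)$, there is a relatively closed set $\Sigma_0\subset\Sigma$ with the following properties.*

1. *$\Sigma\setminus\Sigma_0$ is an embedded topological $(m-2)$-manifold without boundary. It is of class $C^{1,\alpha}$ if $\mathcal N=\mathbb S^1$.*
2. *$\Sigma_0=\emptyset$ if $m=3$, and $\dim_{\mathcal H}\Sigma_0\le m-4$ if $m\ge4$.*

We also obtain a Bernstein-type theorem.

**Theorem 1.4.** *There exists $\delta=\delta(m)>0$ such that the following holds for $p\in[2-\delta,2)$. Let $u:\mathbb R^m\to\mathbb S^1$ be a nonconstant $p$-harmonic map such that either*

1. *$u$ is stationary and $\lim_{R\to\infty}\Theta(0,R)\le1+\delta$, or*
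2. *$m=3$ and $u$ is minimizing in every ball.*

*Then $u(y,z)=z/|z|$, up to isometries of $\mathbb R^m$ and $\mathbb S^1$.*

Finally, we return to the questions of [BVV].

**Theorem 1.5.** *Let $p_n\nearrow2$, and let $u_n:\Omega\to\mathcal N$ be $p_n$-harmonic maps such that $\mu_{u_n}$ converges locally weakly to a Radon measure $\mu_*$ with support $S_*\subset\Omega$.*

1. *Let $\mathcal N=\mathbb S^1$, let the $u_n$ be stationary, and let $\alpha\in(0,1)$. If $\mu_*$ has $(m-2)$-dimensional density $1$ at $x$, then, in a fixed neighborhood of $x$ and up to a subsequence, the sets $\Sigma(u_n)$ are graphs converging in $C^{1,\alpha}$.*
2. *If $\pi_1(\mathcal N)$ is finite and the $u_n$ are minimizing, then $\Sigma(u_n)\to S_*$ locally in Hausdorff distance.*
3. *Assume in addition that $m=3$ and $\pi_1(\mathcal N)\simeq\mathbb Z/2\mathbb Z$. Each point of $S_*$ has a neighborhood in which, for large $n$, the set $\Sigma(u_n)$ is contained in a single embedded arc and lies within $C(2-p_n)$ of a straight line. For each compact $K\subset\Omega$ and large $n$, the set $\Sigma(u_n)\cap K$ contains no closed curve.*

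Thus, for $\mathbb{RP}^2$, interior disclination loops are already absent before the limit is reached. In the second assertion, $\Sigma(u_n)$ cannot be replaced by the whole singular set. Indeed, take as boundary datum on $B_1^3$ the covering map $\mathbb S^2\to\mathbb{RP}^2$. Then $S_*=\emptyset$ by [BVV, Theorem 1.1], whereas every minimizer has a singular point.

Theorem 1.1 is modeled on Allard's theorem [Al]. Uniform regularity theorems of this kind are known for other approximations of the area: the Allen–Cahn energy [Sa], the fractional perimeter [CV], and the self-dual abelian Higgs energy [DHP, NW]. In the last model the energy decays exponentially away from the vortex. Here it is spread over about $1/(2-p)$ dyadic scales, and the phase of the map exerts a long-range force on the defect.

Our proof uses neither a Caccioppoli inequality for the tilt nor a Lipschitz approximation with a bad set. We add to $\beta$ the deviation of $u$ from a straight defect, weighted by $\sqrt{2-p}$. We then blow up under a control of this excess at all smaller scales, in the spirit of Simon's scaling method [Si2]. On each normal slice we subtract a straight defect centered on $\Sigma$, whose contribution vanishes by parity. The remaining errors are summable over the scales, and both the height of $\Sigma$ and the phase of $u$ become harmonic. The lower density bound (Lemma 2.5) and the use of a Pohozaev identity in Section 5 follow ideas of Stern [St]. The interpolation Lemma 5.1 is of Luckhaus type [Lu].

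All our results are interior ones, and the uniform estimates concern multiplicity one. We do not know whether the term $C(2-p)$ in Theorem 1.2 can be removed, nor whether the bound $m-4$ is attained.

## 2. Preliminaries

### 2.1. Conventions and notation

We write $d=m-2$, $\varepsilon=2-p$ and $x=(y,z)\in\mathbb R^d\times\mathbb R^2$. We always assume $p\in[3/2,2)$. A *plane* is an affine $d$-plane, and $\angle(P,P')$ is the norm of the difference of the orthogonal projections on the directions of $P$ and $P'$. Unless otherwise stated, $C$ depends only on $m$ and $\mathcal N$; subscripts indicate further dependence.

We call $u$ *admissible* in either of the following two cases.

- **(C)** $\mathcal N=\mathbb S^1$, and $u$ is weakly $p$-harmonic and stationary for inner variations.
- **(F)** $\pi_1(\mathcal N)$ is finite, and $u$ minimizes the $p$-energy under compactly supported perturbations.

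Identifying $\mu_u$ with its density, we set
$$Q_u=\frac{p\,\varepsilon}{\kappa_p}|Du|^{p-2}Du^{\mathrm T}Du,\qquad T_u=\mu_u\operatorname{Id}-Q_u .$$
Then $Q_u\ge0$ and $\operatorname{tr}Q_u=p\mu_u$. In both cases $\operatorname{div}T_u=0$, which gives the monotonicity formula
$$\Theta(x,r)-\Theta(x,s)=\frac1{\omega_p}\int_{B_r(x)\setminus B_s(x)}\frac{Q_u(x')[x'-x,x'-x]}{|x'-x|^{m+2-p}}\,dx'. \tag{2.1}$$
In particular, $\Theta(x,0)=\lim_{r\to0}\Theta(x,r)$ exists and is upper semicontinuous in $x$.

In case (C), let $j=u^1Du^2-u^2Du^1$, which is the gradient of any local phase of $u$. Set
$$A(\xi)=|\xi|^{p-2}\xi,\qquad S(\xi)=|\xi|^p\operatorname{Id}-p|\xi|^{p-2}\xi\otimes\xi .$$
Then $\operatorname{div}A(j)=0$ in all of $\Omega$, and $T_u=\frac{\varepsilon}{2\pi}S(j)$. We shall use the elementary inequalities
$$|A(\xi)-A(\xi')|\le C|\xi'|^{-\varepsilon}|\xi-\xi'|,\qquad |S(\xi)-S(\xi')|\le C(|\xi|+|\xi'|)^{1-\varepsilon}|\xi-\xi'|. \tag{2.2}$$

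### 2.2. Flat sets

For each ball we fix a plane $P(x,r)$ realizing $\beta(x,r)$.

**Lemma 2.1.** *If $x,x'\in\Sigma$ and $B_{s/2}(x')\subset B_r(x)$, then*
$$\angle(P(x',s),P(x,r))\le C\Bigl(\beta(x',s)+\frac rs\,\beta(x,r)\Bigr).$$

*Proof.* We may assume $\beta(x',s)<1/4$. Each point of $P(x',s)\cap B_{s/4}(x')$ is within $s\beta(x',s)$ of a point of $\Sigma\cap B_r(x)$. It is therefore within $s\beta(x',s)+r\beta(x,r)$ of $P(x,r)$. ∎

We use Reifenberg's theorem in the following form; see [Re] and [DDT, Theorem 1.1].

**Theorem 2.2.** *For every $\tau>0$ there exists $\eta>0$ with the following property. If $0\in\Sigma$ and $\beta(x,r)\le\eta$ for all $x\in\Sigma\cap B_2$ and $r\le2$, there exist a plane $P\ni0$ and a bi-Hölder embedding $\Phi:P\cap B_{3/2}\to\Sigma$, with exponents $1\pm\tau$, such that $|\Phi(x)-x|\le\tau$ and the image of $\Phi$ contains $\Sigma\cap B_1$.*

### 2.3. Known results for a fixed exponent

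**Proposition 2.3.** *Fix $p$.*

1. *An admissible map is of class $C^1$ outside the relatively closed set $\operatorname{Sing}u=\{x:\Theta(x,0)>0\}$.*
2. *A sequence of admissible maps with locally bounded energy has a subsequence converging strongly in $W^{1,p}_{\mathrm{loc}}$ to an admissible map. The limit is minimizing if the maps are. In particular, tangent maps at $x$ exist, are $0$-homogeneous, and have density $\Theta(x,0)$ at the origin.*
3. *The points of $\operatorname{Sing}u$ at which no tangent map is invariant along a $(k+1)$-dimensional subspace form a set of Hausdorff dimension at most $k$.*

For minimizers, the first two assertions are due to [HL1, Lu]. In case (C), they are due to [TW] and [NVV, Lemma 3.17]; see also [St, Sections 2 and 3]. The third is the Federer–Almgren stratification; see [Si1, Chapter 3] and [NVV]. Since continuous maps lift locally, $\Sigma\subset\operatorname{Sing}u$.

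### 2.4. Estimates away from the defects and at the defects

**Lemma 2.4.** *Let $u$ be admissible and $B_{2r}(x)\subset\Omega\setminus\Sigma$. Then*
$$\int_{B_r(x)}|Du|^p\le Cr^{m-p}\quad\text{in case (F)},\qquad \sup_{B_r(x)}|Du|\le Cr^{-m}\int_{B_{2r}(x)}|Du|\quad\text{in case (C)}.$$

*Proof.* Two $W^{1,p}$ liftings on a connected open set differ by a deck transformation [BC]. Hence the local liftings can be patched, and $u$ lifts in $B_{2r}(x)$.

In case (C), the lifting is a $p$-harmonic function. The estimate with the $L^p$ mean on the right holds uniformly in $p\in[3/2,2]$ by [St, Proposition 2.2]. The usual interpolation and absorption argument lowers the exponent to $1$.

In case (F), we may take $x=0$ and $r=1$. By [BVV, Lemma 2.15], if $1<t<2$ and $g:\partial B_t\to\mathcal N$ has a lifting in $W^{1,p}(\partial B_t,\widetilde{\mathcal N})$, then $g$ has an extension $w:B_t\to\mathcal N$ with
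$$\int_{B_t}|Dw|^p\le C\Bigl(\int_{\partial B_t}|Dg|^p\Bigr)^{\frac{p-1}p}. \tag{2.3}$$
By minimality, $F(t)=\int_{B_t}|Du|^p$ satisfies $F'\ge C^{-1}F^{p/(p-1)}$ almost everywhere in $(1,2)$. Integrating gives $F(1)\le C$. ∎

In particular, $\Sigma=\operatorname{Sing}u$ in case (C). In both cases, let $\Sigma_{\mathrm{cyl}}$ be the set of points at which $u$ has a nonconstant tangent map invariant along a $d$-dimensional subspace.

**Lemma 2.5.** *There exists $p_1=p_1(m,\mathcal N)<2$ such that, if $u$ is admissible and $p\ge p_1$, then $\Sigma\subset\overline{\Sigma_{\mathrm{cyl}}}$, and $\Theta(x,0)\ge1$ for every $x\in\overline{\Sigma_{\mathrm{cyl}}}\cap\Omega$.*

*Proof.* Suppose that a ball $B$ misses $\Sigma_{\mathrm{cyl}}$. Then $\operatorname{Sing}u\cap B$ has dimension at most $m-3$, so $B\setminus\operatorname{Sing}u$ is simply connected. The map $u$ has a continuous lifting there, whose derivative is in $L^p$. This lifting belongs to $W^{1,p}(B)$, because $\mathcal H^{m-1}(\operatorname{Sing}u\cap B)=0$. Thus $B$ misses $\Sigma$.

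At a point $x\in\Sigma_{\mathrm{cyl}}$, some tangent map has the form $\gamma'(z/|z|)$ in suitable coordinates. The Euler–Lagrange equation shows that $\gamma'$ is a nonconstant closed geodesic with constant speed. If $\ell'$ is its length, then $\Theta(x,0)=(\ell'/\ell)^p$.

In case (C), $\ell'\ge\ell$. In case (F), $\ell'$ is at least twice the injectivity radius of $\mathcal N$, so the tangent map has energy at least $1/(C\varepsilon)$ in $B_1$. If $\gamma'$ were contractible, the tangent map would lift, and its energy would be at most $C$ by Lemma 2.4. Hence $\gamma'$ is noncontractible for $p$ close to $2$, and $\ell'\ge\ell$. We conclude by upper semicontinuity. ∎

From now on, we assume that $p\ge p_1$.

**Remark 2.6.** Let $p_n\to2$, and let $\xi_n$ be curl-free fields, locally bounded uniformly in $n$, with $\operatorname{div}(|\xi_n|^{p_n-2}\xi_n)=0$. Then a subsequence converges in $L^2_{\mathrm{loc}}$ to a curl-free and divergence-free field. Indeed, locally $\xi_n=D\varphi_n$ and $\Delta\varphi_n=\operatorname{div}(\xi_n-|\xi_n|^{p_n-2}\xi_n)$, where the field in parentheses tends to $0$ uniformly. The claim follows from the Arzelà–Ascoli theorem and Caccioppoli's inequality.

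## 3. Flatness at all scales

**Definition 3.1.** We denote by $\mathscr P(\delta)$ the class of admissible maps on $B_{1/\delta}$ such that $\varepsilon\le\delta$, $0\in\Sigma$, and $\Theta(x,r)\le1+\delta$ whenever $B_r(x)\subset B_{1/\delta}$.

If $u\in\mathscr P(\delta)$ and $1\le L\le1/(2\delta)$, then
$$u(x+r\,\cdot)\in\mathscr P(2L\delta)\qquad\text{for all }x\in\Sigma\cap B_L\text{ and }r\le L. \tag{3.1}$$

**Lemma 3.2.** *Let $u_n\in\mathscr P(\delta_n)$ with $\delta_n\to0$. Up to a subsequence, there is a plane $P\ni0$ such that:*

1. *$\Sigma(u_n)\to P$ locally in Hausdorff distance;*
2. *$\mu_{u_n}\rightharpoonup\mathcal H^d\llcorner P$, and $T_{u_n}e\rightharpoonup e\,\mathcal H^d\llcorner P$ for every $e\in P$;*
3. *in case (C), the fields $\varepsilon_n^{1/p_n}j_n$ are locally uniformly bounded in $\mathbb R^m\setminus P$ and tend to $0$ in $L^2_{\mathrm{loc}}(\mathbb R^m\setminus P)$.*

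*Proof.* Up to a subsequence, $\mu_{u_n}\rightharpoonup\mu$, $Q_{u_n}\rightharpoonup Q\ge0$, and $\Sigma(u_n)$ converges locally to a closed set $Z\ni0$. Moreover, $\operatorname{div}(\mu\operatorname{Id}-Q)=0$.

At points of $\Sigma(u_n)$ we have $1\le\Theta\le1+\delta_n$ by Lemma 2.5. Passing to the limit in (2.1), we find that, for every $x\in Z$,
$$\mu(B_r(x))=\omega_2r^d\quad\text{for all }r>0,\qquad Q(dx')\,(x'-x)=0. \tag{3.2}$$
For the second identity we used that $Q\ge0$. Subtracting this identity at $x$ and at $0$ shows that $Qe=0$ for every $e$ in the linear span $\Pi$ of $Z$. Hence $\partial_e\mu=0$ for $e\in\Pi$, and $\mu$ is invariant along $\Pi$.

By Lemma 2.4, outside $Z$ the measure $\mu$ has a locally bounded density with respect to Lebesgue measure. On the other hand, $\mu(B_r(x))=\omega_2r^d$ for every $x\in\Pi$. Therefore $Z=\Pi$.

We claim that $\mu=0$ outside $\Pi$. In case (F), this follows from Lemma 2.4. In case (C), Lemma 2.4 and Remark 2.6 show that $\varepsilon_n^{1/p_n}j_n$ is locally bounded outside $\Pi$, and converges there in $L^2_{\mathrm{loc}}$ to a curl-free and divergence-free field $\xi$. Outside $\Pi$ we have $\mu=|\xi|^2/(2\pi)$ and $Q=\xi\otimes\xi/\pi$. By (3.2), $\xi(x)$ is orthogonal to $x$ and to $\Pi$. Consequently, $\xi$ is the pullback of a harmonic $1$-form on the unit sphere of $\Pi^\perp$. Such a form vanishes unless $\dim\Pi^\perp=2$. In that case it is a multiple of the angular form, and the multiple is zero because $\mu$ is locally finite. This proves the claim.

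Thus $\mu$ is a multiple of the Hausdorff measure on $\Pi$. By (3.2), $\dim\Pi=d$ and the multiple is $1$. ∎

We now define the excess. For $x\in\Sigma$, let
$$W(x,r)=\{x'\in B_r(x):\operatorname{dist}(x',\Sigma)>r/4\}.$$
In case (C), assume $\beta(x,r)\le1/8$. Let $\mathsf c(x,r)$ be the circle of center $x$ and radius $r/2$ in the $2$-plane normal to $P(x,r)$. Let $j_{x,r}$ be the multiple of the gradient of the angle around $P(x,r)$ that has the same circulation as $j$ along $\mathsf c(x,r)$. We set
$$G(x,r)=\Bigl(\frac{\varepsilon}{r^{d}}\int_{W(x,r)}|j-j_{x,r}|^2\Bigr)^{1/2}.$$
In case (F), we set $G=0$. In both cases the *excess* is the scale-invariant quantity
$$E(x,r)=\beta(x,r)+G(x,r).$$

**Lemma 3.3.** *Given $\eta>0$ and $L\ge1$, there exists $\delta>0$ such that every $u\in\mathscr P(\delta)$ satisfies $E(x,r)\le\eta$ for all $x\in\Sigma\cap B_L$ and $r\le L$. In case (C), moreover, $u$ has degree $\pm1$ on $\mathsf c(x,r)$.*

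*Proof.* By (3.1) and Lemma 3.2, we can make $\beta(x,r)\le\eta'$ for all $x\in\Sigma\cap B_{2L}$ and $r\le2L$, with $\eta'$ as small as we wish. This settles case (F).

In case (C), let $q(x,r)$ be the absolute value of the degree of $u$ on $\mathsf c(x,r)$. By Lemma 2.1, the circles attached to nearby pairs $(x,r)$ are homotopic in the complement of $\Sigma$. Hence $q$ is locally constant, and in particular independent of $r$. By Lemma 2.5, it suffices to compute $q$ at a point $x\in\Sigma_{\mathrm{cyl}}$.

At such a point, $u(x+r_i\,\cdot)$ converges to a tangent map of the form $(z/|z|)^k$ up to isometries, and $1\le|k|^p\le1+\delta$. Thus $k=\pm1$. We may assume that the rescaled planes $P(x,r_i)$ converge to a plane $P'$. By Lemma 2.4, the rescaled maps are equi-Lipschitz locally in $\{x'\in B_{3/4}:\operatorname{dist}(x',P')>2\eta'\}$, so they converge locally uniformly there. It follows that the axis of the tangent map is close to $P'$, and that $q(x,r_i)=1$ for large $i$.

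Finally, $\varepsilon^{1-2/p}\to1$ as $p\nearrow2$. The last assertion of Lemma 3.2 therefore shows that $G(0,1)\to0$ uniformly on $\mathscr P(\delta)$ as $\delta\to0$. We conclude by (3.1). ∎

## 4. Improvement of flatness

### 4.1. The main estimate

We fix $\alpha\in(0,1)$ and set
$$g(t)=\max\{t^\alpha,t^{-1/2}\},\qquad \varepsilon_*=\begin{cases}0&\text{in case (C)},\\ \varepsilon&\text{in case (F)}.\end{cases}$$

**Proposition 4.1.** *For every $\sigma>0$, there exist $L\ge1$ and $K,\delta>0$ such that every $u\in\mathscr P(\delta)$ satisfies*
$$E(0,1)\le\sigma a+K\varepsilon_*,\qquad\text{where}\quad a=\sup\Bigl\{\frac{E(x,s)}{g(s)}:x\in\Sigma\cap B_L,\ 0<s\le L\Bigr\}.$$
*In case (F) with $m=3$, one can take $L=64$ for every $\sigma$.*

*Proof.* Fix $R\ge2$ and $L=32R$. Consider maps $u_n\in\mathscr P(\delta_n)$ such that $\delta_n\to0$, $a_n>0$ and $\varepsilon_{*,n}/a_n\to0$. We shall prove that, along a subsequence,
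$$\limsup_{n\to\infty}\frac{E_{u_n}(0,1)}{a_n}\le C_0R^{\alpha-1}, \tag{4.1}$$
where $C_0$ is independent of $R$. We shall also prove that the left side is $0$ in case (F) with $m=3$.

This implies the proposition. Choose $R$ so that $C_0R^{\alpha-1}<\sigma$, or $R=2$ in the special case. If the conclusion failed for $\delta=1/n$ and $K=n$, we would obtain maps with $a_n\ge E_{u_n}(0,1)>\sigma a_n+n\varepsilon_{*,n}$, a contradiction.

We usually drop the index $n$. We write $o(1)$ for quantities that tend to $0$ as $n\to\infty$ with $R$ fixed, uniformly in the points and scales involved. Constants $C$ do not depend on $R$. By Lemma 3.3, $E(x,s)=o(1)$ for $x\in\Sigma\cap B_L$ and $s\le L$; in particular $a=o(1)$. After a rotation, $P(0,L)=P:=\mathbb R^d\times\{0\}$, and this is the plane of Lemma 3.2.

*Step 1. An approximating graph.* Summing Lemma 2.1 over dyadic scales gives
$$\angle(P(x,s),P)\le C_R\,a\,s^{-1/2}\qquad\text{for }x\in\Sigma\cap B_{L/2},\ s\le L/2. \tag{4.2}$$
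Set $t_0=a^{3/2}$, so that $a\,t_0^{-1/2}=o(1)$. Choose a maximal $t_0$-separated subset of $\Sigma\cap B_{4R}$ containing $0$, which we call the *net*.

Let $x'=(y',z')$ and $x''=(y'',z'')$ be two points of the net at distance $t$. The bound on $\beta(x',2t)$ and (4.2) give $|z'-z''|\le C_Ra\,t^{1/2}$. This is at most $t/2$, so $t\le2|y'-y''|$. By McShane's extension theorem, the net lies on the graph of a function $h:\mathbb R^d\to\mathbb R^2$ such that
$$h(0)=0,\qquad|h(y)-h(y')|\le C_R\,a\,|y-y'|^{1/2}. \tag{4.3}$$

Conversely, we claim that
$$\text{if }|y|\le R,\text{ then }(y,h(y))\text{ is within }3t_0\text{ of the net}. \tag{4.4}$$
Let $x'=(y',z')$ minimize $t=|y'-y|$ on $\Sigma\cap\overline B_{3R}$. Since $\beta(0,L)=o(1)$, we have $t=o(1)$ and $x'\in B_{2R}$. Suppose that $t>t_0$. Then $P(x',2t)$ has slope $o(1)$ by (4.2), so it contains a point of $B_{2t}(x')$ above $y$. This point is within $2t\beta(x',2t)=o(1)t$ of $\Sigma$, which contradicts the choice of $x'$. Hence $t\le t_0$. Now (4.4) follows from the maximality of the net and (4.3).

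By (4.3), along a subsequence $h/a$ converges uniformly on $\overline B{}^d_R$ to a function $h_\infty$. Since $\beta(0,L)\le aL^\alpha$, (4.4) gives
$$h_\infty(0)=0,\qquad\sup_{B^d_R}|h_\infty|\le CR^{1+\alpha}. \tag{4.5}$$

*Step 2. Dyadic shells.* Set $\rho(y,z)=|z-h(y)|$. Let $s$ range over the numbers $2^{-i}R$, $i\ge1$, that are at least $a^{5/4}$, and let $s_0$ be the smallest of them. Thus $t_0=o(1)s_0$ and $s_0=o(1)a$. The set $\{|y|<R,\ \rho<R\}$ is the disjoint union of the *core* and the *shells*
$$U_0=\{|y|<R,\ \rho<s_0\},\qquad U_s=\{|y|<R,\ s\le\rho<2s\}.$$

Let $x\in U_s$, and let $x''$ be a point of the net with $|x-x''|\le s$. By (4.3),
$$s\le\rho(x)\le|x-x''|+C_Ra\,s^{1/2}=|x-x''|+o(1)s .$$
Every point of $\Sigma\cap B_{4R}$ is within $t_0$ of the net, so $\operatorname{dist}(x,\Sigma)>3s/4$.

Cover $B_R^d$ by at most $C(R/s)^d$ balls $B^d_{s/2}(y_i)$ with $|y_i|<R$. By (4.4), there are points $x_i$ of the net within $3t_0$ of $(y_i,h(y_i))$. Then
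$$U_s^i:=U_s\cap\{|y-y_i|<s/2\}\subset W(x_i,3s). \tag{4.6}$$

*Step 3. Comparison with a straight defect on each slice.* We first treat case (C). The map $u$ is continuous on the union of the shells. Hence it has the same degree on all the circles $\{y\}\times\partial B^2_s(h(y))$. In the complement of $\Sigma$, the circle $\mathsf c(x_i,3s)$ is homotopic to one of them. By Lemma 3.3, the common degree is $\pm1$. Let $j_0(z)=\pm z^\perp/|z|^2$ have this degree, and set
$$j_h(y,z)=j_0(z-h(y)),\qquad T_0=\frac\varepsilon{2\pi}S(j_0),\qquad T_h(y,z)=T_0(z-h(y)),\qquad\lambda=\frac a{\sqrt\varepsilon}.$$
Note that $a=o(1)\lambda$.

By (4.2) and (4.3), we have $|j_{x_i,3s}-j_h|\le C_Ra\,s^{-3/2}$ on $U_s^i$. Together with (4.6) and $G(x_i,3s)\le a\,g(3s)$, this gives, for large $n$,
$$\int_{U_s}|j-j_h|^2\le CR^d\lambda^2g(s)^2+C_R\,a^2s^{-1}\le CR^d\lambda^2g(s)^2. \tag{4.7}$$
Using instead that $G(x_i,3s)=o(1)$, we get
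$$\varepsilon\int_{U_s}(|j|^2+|j_h|^2)=o(1).$$
Since $|j_h|\ge1/R$ on $U_s$, (2.2) yields $|S(j)-S(j_h)|\le C(|j|+|j_h|)|j-j_h|$ there. By the Cauchy–Schwarz inequality,
$$\int_{U_s}|T_u-T_h|\le o(1)\,a\,s^{-1/2}. \tag{4.8}$$

In case (F), we set $T_0=T_h=0$. By (4.6) and Lemma 2.4,
$$\int_{U_s}|T_u|\le C(R/s)^d\,\varepsilon\,s^{m-p}\le C_R\,\varepsilon.$$
Since $\varepsilon=o(1)a$ in this case, (4.8) holds again.

In both cases, we also have
$$\int_{U_0}(|T_u|+|T_h|)\le C_R. \tag{4.9}$$

*Step 4. The limit height is harmonic.* Fix $e\in\mathbb R^2$ and $\zeta\in C_c^\infty(B_R^d)$. Fix also a radial function $\chi\in C_c^\infty(B_1^2)$ equal to $1$ on $B^2_{1/2}$. Constants in this step may depend on these choices. We test $\operatorname{div}T_u=0$ with the field
$$X(y,z)=\chi(z)\bigl(-(e\cdot z)D\zeta(y),\ \zeta(y)\,e\bigr).$$
The terms $\chi\,e\otimes D\zeta$ and $-\chi\,D\zeta\otimes e$ of $DX$ cancel against the symmetric tensor $T_u$. We obtain $\int T_u:Y=0$, where
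$$Y=-\chi\,(e\cdot z)\,D^2\zeta-(e\cdot z)\,D\zeta\otimes D\chi+\zeta\,e\otimes D\chi .$$
Set $Y'=Y+\chi\,(e\cdot h(y))\,D^2\zeta$. Then
$$\int\chi\,(e\cdot h)\,T_u:D^2\zeta=\int T_u:Y'. \tag{4.10}$$

We have $|Y'|\le C\rho$. Hence, by (4.8) and (4.9),
$$\Bigl|\int(T_u-T_h):Y'\Bigr|\le C_R\,s_0+o(1)\,a\sum_ss^{1/2}=o(1)\,a .$$

Next, $T_0$ is even in $z$ and its mixed $yz$ blocks vanish, while the $yy$ and $zz$ blocks of $Y$ are odd in $z$. Therefore, for every $y$,
$$\int_{\mathbb R^2}T_h(y,z):Y(y,z-h(y))\,dz=0 .$$
The difference $Y'(y,z)-Y(y,z-h(y))$ is bounded by $C_Ra$. It is supported in $\{1/4\le\rho\le2\}$, where $|T_h|\le C\varepsilon$. Thus $\int T_h:Y'=o(1)a$.

We divide (4.10) by $a$ and pass to the limit with Lemma 3.2. This gives $\int(e\cdot h_\infty)\Delta\zeta\,dy=0$. Hence $h_\infty$ is harmonic in $B^d_R$.

*Step 5. The limit phase is harmonic.* This step concerns case (C) only. On compact subsets of $B_R\setminus P$, the field $j-j_0$ is curl-free and has zero circulation around $P$. We can thus write $j-j_0=\lambda D\psi_n$. On these sets $j_h-j_0=O(a)=o(1)\lambda$, so $D\psi_n$ is bounded in $L^2_{\mathrm{loc}}(B_R\setminus P)$ by (4.7). Moreover,
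$$A(j)-A(j_0)=\lambda M_nD\psi_n,\qquad M_n=\int_0^1DA\bigl(j_0+t(j-j_0)\bigr)\,dt,\qquad\operatorname{div}(M_nD\psi_n)=0 .$$

We claim that $M_n\to\operatorname{Id}$ locally uniformly in $B_R\setminus P$. Indeed,
$$DA(\xi)=|\xi|^{-\varepsilon}\Bigl(\operatorname{Id}-\varepsilon\,\frac{\xi\otimes\xi}{|\xi|^2}\Bigr).$$
On a compact subset, $|j_0|$ is bounded above and below, and $|j|=O(1/\varepsilon)$ by Lemma 3.2. Also, the set of $t\in[0,1]$ for which $|j_0+t(j-j_0)|<\tau$ has measure $O(\tau)$. The claim follows from these facts and $\varepsilon\ln\varepsilon\to0$.

By Rellich's theorem and Caccioppoli's inequality, along a subsequence $D\psi_n\to D\psi$ strongly in $L^2_{\mathrm{loc}}(B_R\setminus P)$, where $\psi$ is harmonic in $B_R\setminus P$.

To remove the singularity on $P$, we consider
$$V_n=\frac{A(j)-A(j_h)}\lambda .$$
The field $A(j_h)$ has no $y$ component and is divergence-free on each slice $\{y\}\times\mathbb R^2$. Thus $\operatorname{div}V_n=0$ in the whole ball $B_R$. By the above, $V_n\to D\psi$ in $L^2_{\mathrm{loc}}(B_R\setminus P)$.

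On the shells, (2.2), (4.7) and $|U_s|\le CR^ds^2$ give
$$\int_{U_s}|V_n|\le CR^d\,s\,g(s).$$
On the core, Hölder's inequality and $\int_{B_{2R}}|j|^p\le C_R/\varepsilon$ give
$$\int_{U_0}\bigl(|A(j)|+|A(j_h)|\bigr)\le C_R\,\varepsilon^{-\frac{p-1}p}s_0^{2/p}+C_R\,s_0\le C_R\,\varepsilon^{-1/2}s_0=o(1)\lambda .$$
Since $\sum_{s\le\tau}s\,g(s)\le C\tau^{1/2}$ for $\tau\le1$, it follows that $V_n\to D\psi$ in $L^1_{\mathrm{loc}}(B_R)$, and that
$$\int_{B_R}|D\psi|\le CR^{d+1+\alpha}.$$
As $P$ has codimension two, $\psi\in W^{1,1}_{\mathrm{loc}}(B_R)$. Passing to the limit in $\operatorname{div}V_n=0$ shows that $\psi$ is harmonic in $B_R$. Therefore
$$\sup_{B_1}|D\psi|\le CR^{-m}\int_{B_R}|D\psi|\le CR^{\alpha-1}. \tag{4.11}$$

*Step 6. Conclusion.* By Step 4 and (4.5),
$$|h_\infty(y)-Dh_\infty(0)y|\le CR^{\alpha-1}\qquad\text{for }|y|\le3/2.$$
If $m=3$, the left side vanishes, since harmonic functions of one variable are affine. We use the graph of $y\mapsto a\,Dh_\infty(0)y$ as a competitor in the definition of $\beta(0,1)$. Since $t_0=o(1)a$, Step 1 yields
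$$\beta(0,1)\le(CR^{\alpha-1}+o(1))\,a,\qquad\text{and}\qquad\beta(0,1)=o(1)\,a\ \text{ if }m=3.$$

In case (C), the sets $W(0,1)$ stay in a fixed compact subset of $\overline B_1\setminus P$. On them, $|j_{0,1}-j_0|\le C_Ra$ by (4.2). Thus, by (4.11),
$$G(0,1)\le\sqrt\varepsilon\,\bigl(\lambda\|D\psi_n\|_{L^2(W(0,1))}+C_Ra\bigr)\le(CR^{\alpha-1}+o(1))\,a .$$
This proves (4.1) and the special case. ∎

### 4.2. Decay of the excess

**Proposition 4.2.** *There exist $\delta,C>0$, depending only on $m,\mathcal N,\alpha$, such that the following holds for $u\in\mathscr P(\delta)$. Let $\eta>0$ be an upper bound for $E(x,r)$ over $x\in\Sigma\cap B_1$ and $r\le1$. Then*
$$E(x,r)\le C(\eta\,r^\alpha+\varepsilon_*)\qquad\text{for all }x\in\Sigma\cap B_{1/2},\ r\le1/2. \tag{4.12}$$
*In case (F) with $m=3$, moreover, $\beta(x,r)\le C\varepsilon$ for these $x$ and $r$.*

*Proof.* Given $\sigma$, (3.1) and Proposition 4.1 show that, if $\delta$ is small, then for all $x\in\Sigma\cap B_{10}$ and $r\le1$,
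$$E(x,r)\le\sigma\sup\Bigl\{\frac{E(x',s)}{g(s/r)}:x'\in\Sigma\cap B_{Lr}(x),\ s\le Lr\Bigr\}+K\varepsilon_*. \tag{4.13}$$

*Step 1. Proof of (4.12).* Take $\sigma=1/4$, and set $b(x)=1-|x|$. For $t>0$, define
$$w(x,r)=\eta\,b(x)^{-\alpha}\bigl(r^\alpha+t\,r^{-1/2}\bigr)+K\varepsilon_* .$$
Let $M$ be the supremum of $E(x,r)/w(x,r)$ over $x\in\Sigma\cap B_1$ and $0<r\le b(x)$. It is finite, because $E\le\eta$ and $w\ge\eta t$.

If $r>b(x)/(2L)$, then $E(x,r)\le\eta\le2L\,w(x,r)$. If $r\le b(x)/(2L)$, each pair $(x',s)$ in (4.13) satisfies $s\le b(x)/2\le b(x')$. Consequently $w(x',s)\le2g(s/r)\,w(x,r)$, and (4.13) gives $E(x,r)\le(M/2+1)\,w(x,r)$.

Hence $M\le\max\{2L,M/2+1\}$, and so $M\le2L$. Letting $t\to0$ proves (4.12).

*Step 2. Case (F) with $m=3$.* Here $L=64$ for every $\sigma$. Let $x\in\Sigma\cap B_7$ and $r\le1$, and set $r'=r/128$. We claim that, for $\delta$ small,
$$\beta(x,r)\le C_1\beta',\qquad\text{where}\quad\beta'=\sup_{x'\in\Sigma\cap B_{2r}(x)}\beta(x',r'), \tag{4.14}$$
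with an absolute constant $C_1$.

By Lemma 3.3, $\beta(x,2r)$ and $\beta'$ are as small as we wish. Following the line $P(x,2r)$, we find a chain of boundedly many points $x_i\in\Sigma\cap B_{2r}(x)$ with the following properties: it contains $x$, consecutive points are at distance at most $r'/4$, and the balls $B_{r'/2}(x_i)$ cover both $\Sigma\cap B_r(x)$ and $P(x,r')\cap B_r(x)$. By Lemma 2.1 and induction along the chain, the lines $P(x_i,r')$ and $P(x,r')$ are within $C\beta'r$ of each other in $B_{2r}(x)$. Using $P(x,r')$ as a competitor for $\beta(x,r)$ gives (4.14).

Now take $\sigma=1/(2C_1)$. Since $g\ge1$, (4.13) and (4.14) give
$$\beta(x,r)\le\tfrac12\sup\{\beta(x',s):x'\in\Sigma\cap B_{3r}(x),\ s\le r/2\}+C_1K\varepsilon .$$
Let $\beta_i$ be the supremum of $\beta(x,r)$ over $x\in\Sigma$ with $|x|<7-6\cdot2^{-i}$ and $r\le2^{-i}$. Then $\beta_i\le\beta_{i+1}/2+C_1K\varepsilon$ and $\beta_i\le1$. Therefore $\beta_0\le2C_1K\varepsilon$. ∎

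### 4.3. Proofs of Theorems 1.1 and 1.2

Assume that $0\in\Sigma$, $\varepsilon\le\delta$ and $\Theta(0,1)\le1+\delta$. If $B_r(x)\subset B_\delta$, monotonicity gives
$$\Theta(x,r)\le\Theta(x,1-\delta)\le(1+\delta)(1-\delta)^{-m}\le1+\delta',\qquad\delta'=C\delta .$$
Thus $u(\delta\delta'\,\cdot)\in\mathscr P(\delta')$. We take $r_0=\delta\delta'/16$ and work with the rescaled map. By Lemma 3.3, the bound $\eta$ in Proposition 4.2 can be made arbitrarily small by decreasing $\delta$, while the constant $C$ there stays fixed.

*Proof of Theorem 1.2.* The first two assertions follow from Proposition 4.2. The third follows from Lemma 3.3 and Theorem 2.2. ∎

*Proof of Theorem 1.1.* Here $\varepsilon_*=0$, so $\beta(x,r)\le C_\alpha\eta\,r^\alpha$ for $x\in\Sigma\cap B_{1/2}$ and $r\le1/2$. By Lemma 2.1, the planes $P(x,r)$ converge as $r\to0$ to a plane $P_x$, and $\angle(P_x,P(x,r))\le C_\alpha\eta\,r^\alpha$. Taking $r=2|x-x'|$, we get, for $x,x'\in\Sigma\cap B_{1/8}$,
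$$\angle(P_x,P_{x'})\le C_\alpha\eta\,|x-x'|^\alpha,\qquad\operatorname{dist}(x',P_x)\le C_\alpha\eta\,|x-x'|^{1+\alpha}.$$
For $\eta$ small, $\Sigma\cap B_{1/8}$ is therefore a Lipschitz graph over a subset of $P_0$. This subset contains $P_0\cap B_{1/16}$, by the nearest point argument used for (4.4), which now applies at every positive distance. The two inequalities above bound the $C^{1,\alpha}$ norm of the graph by $C_\alpha\eta$. ∎

## 5. Homogeneous minimizers in dimension three

In this section, $\mathcal N=\mathbb S^1$ or $\pi_1(\mathcal N)\simeq\mathbb Z/2\mathbb Z$.

### 5.1. Construction of competitors

For $\tau\in(0,1/2]$, we use the Lipschitz triangulations of $\mathbb S^2$ of [BVV, Section 3.2]. They are the rotated copies of a decomposition whose $2$-cells are uniformly bilipschitz to disks of radius $\tau$. We denote the $1$-skeleton by $\Gamma$.

We say that $\Gamma$ is *good* for $f\in W^{1,p}(\mathbb S^2,\mathcal N)$ if $f|_\Gamma$ belongs to $W^{1,p}(\Gamma)$ and is the trace of $f$. Almost every rotated copy is good. Moreover, for $F\ge0$, the average of $\int_\Gamma F$ over all rotations is at most $C\tau^{-1}\int_{\mathbb S^2}F$; see [BVV, Lemma 3.7] and its proof.

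The *charge* of $f$ in a cell is the homotopy class of $f$ on the boundary of that cell. For $\mathbb S^1$, the charges are integers with sum zero. For $\mathbb Z/2\mathbb Z$, an even number of them is nontrivial, and we represent the charges by $0$ and $\pm1$, with signs chosen so that their sum is zero.

**Lemma 5.1.** *Let $\Gamma$ be good for $f$ and $\tilde f$, and assume that these maps have the same charges. Then there exists $w\in W^{1,p}(B_1\setminus\overline B_{1-\tau},\mathcal N)$, with traces $f$ and $\tilde f(\cdot/(1-\tau))$, such that*
$$\int|Dw|^p\le C\tau\int_{\mathbb S^2}(|Df|^p+|D\tilde f|^p)+C\tau^2\int_\Gamma(|Df|^p+|D\tilde f|^p)+C_\tau\Lambda^p .$$
*Here $\Lambda=1+\int_\Gamma(|Df|+|D\tilde f|)$ if $\mathcal N=\mathbb S^1$, and $\Lambda=1$ otherwise.*

*Proof.* Since $\pi_1(\mathcal N)$ is Abelian and the cell boundaries generate $H_1(\Gamma)$, the maps $f|_\Gamma$ and $\tilde f|_\Gamma$ are homotopic. We can arrange that each vertex travels along a geodesic of length at most $C\Lambda$ during the homotopy. For the circle, write $f=\tilde fe^{i\psi}$ on $\Gamma$ with $|\psi|\le C\Lambda$, and use $\tilde fe^{it\psi}$. In the other case, replace the path of each vertex by a shortest path in its homotopy class with fixed endpoints; its length is at most $\operatorname{diam}\widetilde{\mathcal N}$.

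These geodesics define $w$ on the radial edges of the shell. On the boundary of each radial face, $w$ is now a contractible loop. It extends to the face with energy at most $C\tau$ times the energy of the loop. For the circle, one extends the phase; in the other case, this is [BVV, Lemma 2.13]. Finally, we extend $w$ homogeneously in each $3$-cell, with energy at most $C\tau$ times the energy on its boundary. Summing over the cells gives the estimate. ∎

Given distinct points $b_1^\pm,\dots,b_k^\pm\in\mathbb S^2$, let $L_l$ be the line through $b_l^+$ and $b_l^-$. Let $z_l$ be an isometric complex coordinate normal to $L_l$ and vanishing on it, oriented so that $z_l/|z_l|$ has degree $\pm1$ around $b_l^\pm$ on $\mathbb S^2$. We set
$$v_b=\gamma\Bigl(\prod_{l=1}^k\frac{z_l}{|z_l|}\Bigr),\qquad\text{so that}\qquad|Dv_b|\le\frac\ell{2\pi}\sum_{l=1}^k\frac1{\operatorname{dist}(\cdot,L_l)}. \tag{5.1}$$
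For $x\in\mathbb S^2$, the triangle $x\,b_l^+b_l^-$ has circumradius at most $1$. Therefore
$$\operatorname{dist}(x,L_l)\ge\tfrac12|x-b_l^+|\,|x-b_l^-|\ge\tfrac14|b_l^+-b_l^-|\min_\pm|x-b_l^\pm|. \tag{5.2}$$

For fixed points $b_l^\pm$, the products $\operatorname{dist}(\cdot,L_l)^{-1}\operatorname{dist}(\cdot,L_{l'})^{-1}$ with $l\ne l'$ are integrable both on $B_1$ and on $\mathbb S^2$. The cross terms in the $p$-th power of (5.1) thus contribute a bounded amount, and we get
$$\limsup_{p\nearrow2}\mu_{v_b}(B_1)\le\sum_l|b_l^+-b_l^-|,\qquad\limsup_{p\nearrow2}\ \varepsilon\int_{\mathbb S^2}|Dv_b|^p\le C\sum_l|b_l^+-b_l^-|^{-2}. \tag{5.3}$$

### 5.2. The density of a homogeneous minimizer

**Proposition 5.2.** *For every $\delta>0$, there exists $p_0<2$ such that, for $p\in[p_0,2)$, every $0$-homogeneous minimizing $p$-harmonic map $v:\mathbb R^3\to\mathcal N$ satisfies $\Theta(0,1)\le1+\delta$.*

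*Proof.* Let $f=v|_{\mathbb S^2}$ and $\mathcal E=\int_{\mathbb S^2}|Df|^p$, so that $\int_{B_1}|Dv|^p=\mathcal E/(3-p)$.

*Step 1. If $\mathcal N=\mathbb S^1$, then*
$$\int_{\mathbb S^2}|Df|\le C(\varepsilon\mathcal E)^{1/p}. \tag{5.4}$$
Let $S$ be the tangential part of $S(j)$ on $\mathbb S^2$. Testing the stationarity of $v$ with fields $\zeta(|x|)Y(x/|x|)$, where $Y$ is tangent to $\mathbb S^2$, gives $\operatorname{div}S=0$ on $\mathbb S^2$. The trace of $S$ is $\varepsilon|j|^p$, and its trace-free part $S^\circ$ has norm $p|j|^p/\sqrt2$. Moreover,
$$\operatorname{div}S^\circ=-\tfrac12\nabla\operatorname{tr}S .$$

The divergence is an elliptic operator on trace-free symmetric tensors of a surface. On $\mathbb S^2$ it is injective, because there are no nonzero holomorphic quadratic differentials. Hence $S^\circ=\mathcal K(\operatorname{tr}S)$, where $\mathcal K$ is a classical pseudodifferential operator of order zero that is independent of $p$ and commutes with rotations. Such an operator is of weak type $(1,1)$ [Ste, Chapters I and VI]. We apply this to mollifications of $S$ over $SO(3)$ and pass to the limit, obtaining
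$$\bigl\||j|^p\bigr\|_{L^{1,\infty}}\le C\varepsilon\mathcal E .$$
Since $1/p\le2/3$, Kolmogorov's inequality gives (5.4).

*Step 2. For $p$ close to $2$, we have $\varepsilon\mathcal E\le C$.* Set $M=1+\int_{\mathbb S^2}|Df|$ if $\mathcal N=\mathbb S^1$, and $M=1$ otherwise. Choose a good $\Gamma$ such that
$$\int_\Gamma|Df|^p\le\frac C\tau\,\mathcal E,\qquad\int_\Gamma|Df|\le\frac C\tau\int_{\mathbb S^2}|Df| .$$
The charges $D_c$ of $f$ then satisfy $\sum_c|D_c|\le C_\tau M$.

In each cell $c$, place $|D_c|$ points carrying the sign of $D_c$, at distance at least $1/C_\tau$ from $\Gamma$ and at least $M^{-1/2}/C_\tau$ from each other. Pair the positive points with the negative ones in any way, and let $\tilde f=v_b|_{\mathbb S^2}$. This map has the same charges as $f$. Paired points lie in different cells, so (5.1) and (5.2) give
$$|D\tilde f(x)|\le C_\tau\sum_b\frac1{|x-b|}\le C_\tau\Bigl(\frac1{\min_b|x-b|}+M\Bigr).$$
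For the last inequality we used that, apart from the nearest one, at most $C_\tau Mt^2$ of the points lie within distance $t$ of $x$. It follows that
$$\int_{\mathbb S^2}|D\tilde f|^p\le C_\tau\Bigl(\frac M\varepsilon+M^p\Bigr),\qquad|D\tilde f|\le C_\tau M\quad\text{on }\Gamma .$$

We compare $v$ with the map given by Lemma 5.1 in the shell and by the homogeneous extension of $\tilde f$ in $B_{1-\tau}$. This yields
$$\mathcal E\le C\tau\mathcal E+C_\tau\Bigl(\frac M\varepsilon+M^p\Bigr).$$
Fixing $\tau$ small, we get $\varepsilon\mathcal E\le C(M+\varepsilon M^p)$. If $M=1$, we are done. For the circle, (5.4) gives
$$\varepsilon\mathcal E\le C\bigl(1+(\varepsilon\mathcal E)^{1/p}\bigr)+C\varepsilon(1+\varepsilon\mathcal E),$$
and the bound follows for small $\varepsilon$.

*Step 3. Concentration.* Assume for contradiction that there are $p_n\nearrow2$ and homogeneous minimizers $v_n$ with $\Theta(0,1)>1+\delta$. By Step 2, up to a subsequence,
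$$\frac{\varepsilon_n}{\kappa_{p_n}}|Df_n|^{p_n}\,\mathcal H^2\rightharpoonup\nu\quad\text{on }\mathbb S^2,$$
and $\operatorname{Sing}v_n\cap\mathbb S^2$ converges to a closed set $F$. In polar coordinates, $\mu_{v_n}\rightharpoonup dr\otimes\nu$.

By homogeneity, $\operatorname{Sing}v_n\cap\mathbb S^2\subset\Sigma_{\mathrm{cyl}}(v_n)$. Lemma 2.5 therefore gives $\theta_a:=\nu(\{a\})\ge1$ for every $a\in F$, and $F$ is finite. By Lemma 2.4, $\int|Df_n|^{p_n}$ is locally bounded outside $F$. For the circle we use here (5.4) and Step 2, which show that $|Df_n|$ is even locally uniformly bounded outside $F$. Hence
$$\nu=\sum_{a\in F}\theta_a\delta_a,\qquad\sum_{a\in F}\theta_a\ge2+2\delta. \tag{5.5}$$

*Step 4. If $\mathcal N=\mathbb S^1$, then $\theta_a=D_a^2$.* Here $D_a$ is the degree of $f_n$ on a fixed small circle around $a$, which is constant along a subsequence.

By Remark 2.6, $j_n\to j_*$ in $L^2_{\mathrm{loc}}(\mathbb S^2\setminus F)$, where $j_*$ is closed and coclosed. By (5.4), $j_*$ is integrable. Near $a$, it is thus the real part of a holomorphic form with at most a simple pole. Its circulation around $a$ is $2\pi D_a$. Its flux is zero, because $\operatorname{div}A(j_n)=0$ on the whole sphere. In geodesic polar coordinates $(r,\vartheta)$ centered at $a$, we obtain $j_*=D_a\,d\vartheta+O(1)$.

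The field $Y=\sin r\,\partial_r$ satisfies $\nabla Y=\cos r\operatorname{Id}$. Let $\chi_t=\chi(r/t)$, where $\chi$ is a cutoff function equal to $1$ near $0$ and $t$ is small. Testing $\operatorname{div}S(j_n)=0$ with $\chi_tY$ gives
$$\varepsilon_n\int\chi_t\cos r\,|j_n|^{p_n}=-\int S(j_n)[\nabla\chi_t,Y].$$
Letting $n\to\infty$, we find
$$2\pi\theta_a=-\int\bigl(|j_*|^2-2(j_*\cdot\partial_r)^2\bigr)\,\partial_r\chi_t\,\sin r=2\pi D_a^2+O(t).$$
The claim follows as $t\to0$.

*Step 5. Reconnection.* Let $\tau$ be small compared with the distances between the points of $F$. By Fatou's lemma, we can choose $\Gamma$ disjoint from $F$, good for all $f_n$, and such that $\int_\Gamma|Df_n|^{p_n}$ is bounded along a subsequence.

For large $n$, the cells that do not meet $F$ have charge zero. We may assume that the charge $D_a$ of the cell containing $a\in F$ does not depend on $n$. For both targets,
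$$\theta_a\ge D_a^2 .$$
This is Step 4 for the circle. In the other case it follows from $\theta_a\ge1\ge|D_a|$.

Let $2k=\sum_a|D_a|$. List the points of positive charge as $a_1^+,\dots,a_k^+$ and those of negative charge as $a_1^-,\dots,a_k^-$, in any order, repeating each point $|D_a|$ times. Choose distinct points $b_l^\pm$ inside the cells containing $a_l^\pm$. We compare $v_n$ with the map equal to $v_b(\cdot/(1-\tau))$ in $B_{1-\tau}$ and given by Lemma 5.1 in the shell. By (5.3) and Step 2,
$$\sum_{a\in F}\theta_a=\lim_{n\to\infty}\mu_{v_n}(B_1)\le\sum_{l=1}^k|a_l^+-a_l^-|+C'\tau, \tag{5.6}$$
where $C'$ depends on $\nu$ but not on $\tau$. For small $\tau$, each of the following three cases is impossible.

- If $k\le1$, the right side of (5.6) is at most $2+C'\tau$. This contradicts (5.5).
- If some $|D_a|\ge2$, the left side is at least $2k+2$, while the right side is at most $2k+C'\tau$.
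- Otherwise $k\ge2$ and the points $a_l^\pm$ are distinct. Exchanging $a_1^-$ and $a_2^-$ if necessary, we may assume that $a_1^+$ and $a_1^-$ are not antipodal. The right side is then at most $2k-c+C'\tau$, where $c>0$ depends only on $F$. The left side is at least $2k$.

This contradiction proves the proposition. ∎

### 5.3. Proofs of Theorems 1.3 and 1.4

*Proof of Theorem 1.3.* Let $\delta$ be given by Theorem 1.1 or Theorem 1.2, with $\eta=1/2$. Choose $p_0\ge2-\delta$ so that Proposition 5.2 holds with $\delta/2$. The set
$$\Sigma_0=\{x\in\Sigma:\Theta(x,0)\ge1+\delta\}$$
is relatively closed. If $x\in\Sigma\setminus\Sigma_0$, then $\Theta(x,r)\le1+\delta$ for some $r>0$. Hence $\Sigma$ is a submanifold of the stated regularity near $x$.

Suppose that a tangent map at $x$ is invariant along an $(m-3)$-dimensional subspace. It is then induced by a $0$-homogeneous minimizer on $\mathbb R^3$. The two maps have the same density, since $\Theta$ is normalized by the straight defect in each dimension. By Proposition 5.2, $x\notin\Sigma_0$. If $m=3$, this applies to every $x$, so $\Sigma_0=\emptyset$. If $m\ge4$, Proposition 2.3 gives $\dim_{\mathcal H}\Sigma_0\le m-4$. ∎

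*Proof of Theorem 1.4.* In the first case, monotonicity gives $\Theta(x,r)\le1+\delta$ for all $x$ and $r$. If $\Sigma$ were empty, Lemma 2.4 would give $\sup_{B_R}|Du|\le C_p/R$ for all $R$, and $u$ would be constant. We may therefore assume that $0\in\Sigma$, so that $u(R\,\cdot)\in\mathscr P(\delta)$ for every $R$.

For $\delta$ small, Lemma 3.3 and Proposition 4.2 with $\alpha=1/2$ give $E(x,r)\le C(r/R)^{1/2}$ for all $x\in\Sigma$, all $r>0$ and all large $R$. Thus $E\equiv0$. This means that $\Sigma$ is a plane and that $j$ is, up to sign, the gradient of the angle around it. The conclusion follows.

In the second case, we use the extension theorem of Hardt and Lin [HL1, Theorem 6.2] and the interpolation inequality of [BVV, Corollary A.2]. Together they show that (2.3) holds for every $g\in W^{1,p}(\partial B_t,\mathbb S^1)$, with a constant depending on $p$. As in Lemma 2.4, we deduce that $\Theta(0,R)\le C_p$ for all $R$.

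By Proposition 2.3 and (2.1), the maps $u(R_i\,\cdot)$ converge for some $R_i\to\infty$ to a $0$-homogeneous minimizer, whose density is $\lim_{R\to\infty}\Theta(0,R)$. For $p$ close to $2$, Proposition 5.2 reduces the second case to the first. ∎

## 6. Convergence of the defect sets

*Proof of Theorem 1.5.* We write $\Sigma_n=\Sigma(u_n)$.

For the second assertion, suppose first that $x_n\in\Sigma_n$ converges to $x\in\Omega$ along a subsequence. Then $\mu_*(\overline B_r(x))\ge\omega_2r^d$ for small $r$ by Lemma 2.5, so $x\in S_*$. Conversely, if a ball $B_{2r}(x)$ misses $\Sigma_n$ along a subsequence, then $\mu_*(B_r(x))=0$ by Lemma 2.4. This proves the local Hausdorff convergence.

Next, in either setting, let $\mu_*$ have density $1$ at $x$. There are points $x_n\in\Sigma_n$ converging to $x$; otherwise Lemma 2.4 would give $\mu_*(B_r(x))=O(r^m)$. Choose $r$ such that $\mu_*(\overline B_r(x))<(1+\delta)\omega_2r^d$. Then $\Theta_{u_n}(x_n,r)\le1+\delta$ for large $n$, and Theorem 1.1 or Theorem 1.2 applies in $B_r(x_n)$. The first assertion follows from Theorem 1.1, with an exponent in $(\alpha,1)$, and the Arzelà–Ascoli theorem.

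For the third assertion, we use [BVV, Propositions 5.8, 5.16, 5.17 and Corollary 6.8]. They show that, when $m=3$ and $\pi_1(\mathcal N)\simeq\mathbb Z/2\mathbb Z$, the set $S_*$ is locally a finite union of segments without branching points, and that $\mu_*$ is stationary with density $1$ in our normalization. Thus $\mu_*$ coincides near each point of $S_*$ with the length measure on a line. By the preceding paragraph, Theorem 1.2 applies near each such point. This gives the statements about the arc and the distance to a line.

It remains to exclude loops. Suppose that $\Sigma_n\cap K$ contains a closed curve $\mathcal C_n$ for infinitely many $n$. Let $x_n$ be a point of $\mathcal C_n$ farthest from the origin. Up to a subsequence, $x_n\to x\in S_*$. By Theorems 1.2 and 2.2, there are a fixed $\varrho>0$, unit vectors $e_n$, and embeddings $\Phi_n:(-3\varrho/2,3\varrho/2)\to\Sigma_n$ whose images contain $\Sigma_n\cap B_\varrho(x_n)$, such that
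$$\sup_t|\Phi_n(t)-x_n-te_n|\to0 .$$

The set of $t\in(-\varrho/2,\varrho/2)$ such that $\Phi_n(t)\in\mathcal C_n$ is nonempty and relatively closed. It is also open, because $\Phi_n^{-1}$ maps a short open subarc of $\mathcal C_n$ onto an open interval. Hence $\mathcal C_n$ contains both points $\Phi_n(\pm\varrho/4)$. One of them satisfies
$$|\Phi_n(\pm\varrho/4)|^2\ge|x_n|^2+\frac{\varrho^2}{16}-o(1).$$
For large $n$, this contradicts the choice of $x_n$. ∎
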